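# The sharp exponent in Buffon's needle problem for planar Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $n$-th generation of the four-corner Cantor set has Favard length at most $(\log n)^C/n$. The best previous upper bound was $n^{-1/5+\varepsilon}$, and the known lower bound is $c\log n/n$. More generally, the $2^{-n}$-neighbourhood of every uniformly disconnected Ahlfors 1-regular planar set has Favard length $n^{-1+o(1)}$. This includes every non-collinear self-similar set of dimension one with the open set condition.

## 1. Introduction

The Favard length $\operatorname{Fav}(E)$ of a planar set is the average length of its orthogonal projections. Write $E(\delta)$ for the closed $\delta$-neighbourhood of $E$. If $E$ is compact, purely unrectifiable and of finite length, then $\operatorname{Fav}(E(\delta))\to0$ by Besicovitch's theorem. Buffon's needle problem asks for the rate. The basic example is $\mathcal K_n$, the union of the $4^n$ squares in the $n$-th generation of the four-corner Cantor set.

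### Previous results

Mattila's energy estimate [17] gives $\operatorname{Fav}(\mathcal K_n)\ge c/n$. Peres and Solomyak [19, 20] showed that energy estimates are sharp for certain random Cantor sets; see [5, 6] for recent developments. They asked for the true order for $\mathcal K_n$. Deterministic sets have proved much harder.

* **The four-corner set.** The upper bound $C\exp(-c\log_*n)$ of [19] was improved to $C_\varepsilon n^{-1/6+\varepsilon}$ by Nazarov, Peres and Volberg [18], and to $C_\varepsilon n^{-1/5+\varepsilon}$ by Marshall [15]. Bateman and Volberg [1] proved the lower bound $c\log n/n$.
* **Self-similar sets without rotations.** Power laws are known for the gasket and for certain arithmetic families [2, 3, 14, 15]. For general equicontractive systems the best bound is $C\exp(-c\sqrt{\log n})$, due to Bond and Volberg [4].
* **Special examples with rotations.** For each $\alpha<1$, Jia, Mangiapanello, Marshall and Risner [11] constructed a self-similar set, depending on $\alpha$, with decay $O(n^{-\alpha})$.
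* **General sets.** The bounds of Tao [21] and Dąbrowski [8] decay like iterated logarithms.

The bound $C_\varepsilon n^{-1+\varepsilon}$ has been conjectured for $\mathcal K_n$ and for wide classes of self-similar sets; see [13] and [8, §1.3]. We prove it without assuming self-similarity.

### New results

An *$r$-chain* is a finite sequence whose consecutive points are at distance at most $r$. A *regular Cantor set* with constant $A\ge2$ is a compact set $E\subset\mathbb R^2$ of diameter at most $A$ which is the support of a probability measure $\mu$ and satisfies:

* **(R)** $r/A\le\mu(B(z,r))\le Ar$ for $z\in E$ and $0<r\le1$;
* **(D)** for every $r>0$, every $r$-chain in $E$ has diameter at most $Ar$.

**Theorem 1.** *For every regular Cantor set $E$ and every $n\ge16$,*
$$\frac cn\le \operatorname{Fav}\big(E(2^{-n})\big)\le\frac{\exp\big(C(\log\log n)^2\big)}{n},$$
*where $c,C>0$ depend only on $A$.*

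**Theorem 2.** *Let $E$ be the attractor of maps $S_i(z)=z/k+b_i$, $1\le i\le k$, where $k\ge2$ and the sets $S_i(E)$ are disjoint. Then $\operatorname{Fav}(E(2^{-n}))\le(\log n)^C/n$ for large $n$. In particular,*
$$c\,\frac{\log n}{n}\le\operatorname{Fav}(\mathcal K_n)\le\frac{(\log n)^C}{n}.$$

The upper bounds are new, and the lower bounds are those of [17] and [1]. We do not determine the exact power of $\log n$.

**Sets covered by Theorem 1.** Suppose that $E$ satisfies (R) and is *uniformly non-flat*: for some $c>0$, no set $E\cap B(z,r)$ with $z\in E$ and $r\le1$ lies within $cr$ of a line. Then (D) holds with some constant.

Indeed, otherwise a limit of rescaled copies of $E$ would be a regular, uniformly non-flat set containing a nondegenerate continuum. This continuum has finite length, so the limit set has an approximate tangent at almost every point of it [10, Chapters 2–3]. Lower regularity makes this a true tangent, a contradiction.

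A self-similar set of dimension one with the open set condition satisfies (R) [10, Chapter 8]. If it is not contained in a line, it is uniformly non-flat, because every ball centred on it contains a similar copy of comparable size. Thus Theorem 1 applies, with arbitrary rotations, reflections and contraction ratios.

### Method

A point has a *collision* at a given scale if a very narrow cone around the projection direction meets $E$ at that scale. The proof has three steps.

1. Few collisions force the projection to be, locally, an approximate tiling with constant density.
2. When the direction changes, the tiles move at different speeds and destroy the constant density. So approximate tilings occur in few directions, and collisions are frequent.
3. Collisions at distant scales are almost uncorrelated. A second moment estimate turns frequent collisions into high density, and hence into a short projection.

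The link with tilings goes back to Kenyon [12]. Counting scales at which a cone meets the set is used in [16, 8]. The iteration in Section 6 is in the spirit of [18, 19]. Lemma 4.1 is an additive energy estimate of the type proved in [9, 7].

### Notation

Put $\pi_s(x,y)=x+sy$. By exchanging coordinates, it suffices to bound $\int_{-1}^1|\pi_sE(\delta)|\,ds$. The part of a set or measure *over* $J\subset\mathbb R$ is its restriction to $\pi_s^{-1}(J)$. Let $\mathbb P=\mu\times ds/2$ on $E\times[-1,1]$.

Throughout, $N$ is a large power of two. Constants depend only on $A$, or on $E$ in Section 7. We write $X\lesssim Y$ for $X\le CY$, and
$$X\lessapprox Y\quad\text{for}\quad X\le\exp\big(C(\log\log N)^2\big)\,Y.$$

For $j\ge0$, let $Q_j(z)$ be the set of points joined to $z$ by a $2^{-j}$-chain in $E$. These *cubes of generation $j$* form nested partitions of $E$. They have diameter and mass comparable to $2^{-j}$, and distinct ones are more than $2^{-j}$ apart. A cube dilated by $2^j$, with normalized measure, is a regular Cantor set with constant $A^3$.

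Fubini's theorem and (R) give, for $z\in E$ and $0<w\le H$,
$$\int_{-2}^2\mu\{z'\in B(z,H):|\pi_s(z'-z)|\le w\}\,ds\lesssim\int_{B(z,H)}\min\Big(1,\frac w{|z'-z|}\Big)d\mu(z')\lesssim w\log\frac{2H}w. \tag{1.1}$$

## 2. Approximate tilings occur in few directions

In this section constants depend only on a fixed $\gamma\in(0,1)$. Fix $q>0$ and parameters
$$\log_2N\le L\le(\log N)^4,\qquad \tfrac1N\le\kappa\le1,\qquad 2^{-L}\le\omega_1\le\tfrac1N,\qquad 0<\omega\le N^{-10}\omega_1.$$
Let $\nu$ be a finite measure on $\mathbb R\times[-1,1]$.

Call $s\in\mathbb R$ a *tiling direction* if there are $d\in[1,2]$, $a\in\mathbb R$, and a partition of $\mathbb R$ into intervals of length $\omega_1$ (*coarse cells*), each divided into intervals of length $\omega$ (*fine cells*), with the following two properties.

**(T1)** Over $[-8,8]$, the measure $\nu$ has no mass in the gap $a<y<a+\gamma$. Over $[-2,2]$, it has mass at least $q$ on each side of the gap.

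**(T2)** Let $\rho$ be the density obtained by spreading $\pi_s\nu$ uniformly on each fine cell. Call a coarse cell *mixed* if $\nu$ has mass over it on both sides of the gap. Then $\int_{-7}^7\varepsilon\le\kappa$, where
$$\varepsilon=(\sqrt\rho-\sqrt d)^2+(\rho+d)\mathbf 1_{\rm mixed}.$$

Call $s$ a *strong* tiling direction if (T2) holds with $\varepsilon$ replaced by
$$\varepsilon^\sharp=|\rho-d|+(\rho+d)\mathbf 1_{\rm mixed}.$$
Note that $\varepsilon\le\varepsilon^\sharp\lesssim\varepsilon+\sqrt\varepsilon$.

**Lemma 2.1.** *In any interval of length one, the tiling directions have outer measure $\lessapprox\kappa/q$. The strong tiling directions have outer measure at most $L^C\kappa/q$.*

*Proof.* We may assume that $q\ge6\kappa$ and that tiling directions exist. Think of $s$ as time, so that the projection of $(x,y)$ moves with velocity $y$.

**Step 1: the velocity field.** For a tiling direction, define two step functions on $[-7,7]$. Put $f=1$ on coarse cells with no mass below the gap, and $f=0$ on the others. On a fine cell of positive mass which is not in a mixed cell, let $u$ be the $\nu$-mean of $y$ over that cell. Elsewhere put $u=a+\gamma f$. Then
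$$|u|\le1,\qquad u\ge a+\gamma\ \text{ where }f=1,\qquad u\le a\ \text{ where }f=0.$$

Since $\rho\le2d+2\varepsilon$, (T1) gives $q\le4|\{f=v\}\cap[-3,3]|+3\kappa$ for $v=0,1$. So each value of $f$ occupies length at least $q/8$ in $[-3,3]$.

Suppose that $J\subset[-7,7]$ is an interval with $\operatorname{avg}_J\varepsilon^\sharp\lesssim\theta\le1$. Let $\phi$ be a smooth function supported in $J$, at distance at least $\omega$ from its endpoints. Comparing integrals on each fine cell gives
$$\Big|\int\phi\circ\pi_s\,d\nu-d\int\phi\Big|+\Big|\int y\,\phi\circ\pi_s\,d\nu-d\int\phi u\Big|\lesssim|J|\big(\theta\|\phi\|_\infty+\omega\|\phi'\|_\infty\big). \tag{2.1}$$

**Step 2: intervals on which the velocity oscillates.** Let $\psi_J$ equal $1$ on the right half of $J$, $-1$ on the left half, and $0$ elsewhere. Put $\tau=c_0/L$ with $c_0$ small. Call $J\subset[-3,3]$ *active* if
$$\Big|\int\psi_Ju\Big|\ge\tau|J|\quad\text{and}\quad\Big|\int\psi_Jf\Big|\ge\tau|J|.$$
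Each value of $f$ then occupies a proportion at least $\tau$ of $J$. An *active family at scale $r$* consists of disjoint active intervals with lengths in $[r,2r)$, where $r\ge N^{-3}\omega_1/2$ is a power of two.

*Claim.* Suppose that $[-3,3]$ contains $n$ disjoint intervals of length at least $R$, in each of which both values of $f$ have proportion at least $\beta$. If $n\beta R\ge N^{-2}$, there is an active family at a scale $r\le R$ with total length $\gtrsim n\beta R/L$.

Divide each given interval into equal parts of length in $[R/2,R]$. By sliding one part and using continuity, we find a subinterval of that length with the same proportions as the whole. Shrink this subinterval towards any point near which $f$ takes its less frequent value. At some moment the interval is *balanced*, meaning that $f$ has mean $1/2$ on it. Vitali's covering lemma now gives disjoint balanced intervals of length at most $R$ and total length $H\gtrsim n\beta R$.

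On a balanced interval $J$ we have $\int_Ju(f-\frac12)\ge\gamma|J|/4$. Parseval's identity for the Haar system gives
$$\sum_{J'}\frac1{|J'|}\Big(\int\psi_{J'}u\Big)\Big(\int\psi_{J'}f\Big)\ge\frac{\gamma H}4,$$
where $J'$ runs over the balanced intervals and their descendants under bisection.

Each term has modulus at most $|J'|$, and vanishes unless $J'$ contains one of the $O(1/\omega_1)$ jumps of $f$. Thus intervals shorter than $N^{-3}\omega_1$ contribute $O(N^{-3})$, which is negligible. The other lengths fall into $O(L)$ classes $[r,2r)$. Within a class the intervals are disjoint, and the inactive ones contribute at most $\tau H$. For small $c_0$, the active intervals in some class therefore have total length $\gtrsim H/L$. This proves the claim.

**Step 3: an active family excludes nearby directions.** Let $c_1$ be small. Suppose that the tiling direction $s_0$ has an active family at scale $r\le c_1\tau$, of total length at least $h$. Put $\theta=(\kappa/h)^{1/2}$ and assume $\theta\le c_1\tau$. We show that every tiling direction $s$ satisfies
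$$|s-s_0|\le c_1\tau^2r\quad\Longrightarrow\quad|s-s_0|\lesssim\theta r/\tau. \tag{2.2}$$
When both directions are strong, the same proof works with $\theta=\kappa/h$.

The fivefold dilates of the active intervals have bounded overlap. Hence one active interval $J$ satisfies $\operatorname{avg}_{5J}\varepsilon^\sharp\lesssim\theta$ for both $s$ and $s_0$.

Choose a smooth $\phi$ supported in $J$, with $|\phi'|\le1$ and $|\phi''|\lesssim1/(\tau r)$, such that $\phi'=\psi_J$ outside a set of length $\tau|J|/4$. Put $\Phi(\sigma)=\int\phi\circ\pi_\sigma\,d\nu$. Since $\omega/r\le2N^{-7}$, applying (2.1) to $\phi'$ gives
$$|\Phi'(s_0)|=\Big|\int y\,\phi'\circ\pi_{s_0}\,d\nu\Big|\ge\tau r/4.$$
For $|\sigma-s_0|\le r$ we have
$$|\Phi''(\sigma)|\lesssim(\tau r)^{-1}\nu\big(\pi_{s_0}^{-1}(3J)\big)\lesssim1/\tau.$$
Therefore $|\Phi(s)-\Phi(s_0)|\ge\tau r|s-s_0|/8$.

Let $d_s,d_{s_0}$ be the two values of $d$. Applying (2.1) to a fixed bump supported in $[-1,1]$ gives $|d_s-d_{s_0}|\lesssim\theta+|s-s_0|$. Applying it to $\phi$ then gives
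$$|\Phi(s)-\Phi(s_0)|\lesssim r^2(\theta+|s-s_0|).$$
As $r\le c_1\tau$, the two estimates imply (2.2).

**Step 4: iteration.** With a small constant $c$, define
$$R_0=c_1\tau,\qquad h_0=cq/L^2,\qquad\theta_i=(\kappa/h_i)^{1/2},\qquad h_{i+1}=c\,h_i\theta_i/L^2.$$
Let $k$ be the first index with $\theta_k>c_1\tau$. Since $\theta_0\ge1/N$ and $\theta_{i+1}\ge\theta_i^{1/2}$, we have $k\lesssim\log\log N$.

For each tiling direction, the claim applied to $[-3,3]$ gives an active family at a scale $r_0\le R_0$ of total length at least $h_0$. For $i<k$, apply the claim to the $i$-th family with $\beta=\tau$ and $R=R_{i+1}:=\theta_ir_i$. This is allowed because $h_i\theta_i\ge\kappa$. It gives an active family at a scale $r_{i+1}\le R_{i+1}$ of total length at least $h_{i+1}$.

There are at most $(CL)^k$ sequences $(r_0,\dots,r_{k-1})$. Consider the tiling directions in our unit interval that have one given sequence. Suppose they are covered by $n_i$ intervals of length $R_i$. Subdivide these into intervals of length $c_1\tau^2r_i$ and use (2.2). We obtain a cover by $n_{i+1}$ intervals of length $R_{i+1}$, with
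$$n_{i+1}R_{i+1}\lesssim\tau^{-3}\theta_i\,n_iR_i.$$
Since $h_k<\kappa/(c_1\tau)^2$, the total outer measure is at most
$$L^{C(k+1)}\prod_{i<k}\theta_i\le L^{C'(k+1)}\frac{h_k}{h_0}\le L^{C''(k+1)}\frac\kappa q\lessapprox\frac\kappa q.$$

For strong tiling directions, use one step with $\theta_0=\kappa/h_0$. If this exceeds $c_1\tau$, the asserted bound is trivial. ∎

## 3. Collisions are frequent

Let $E$ be a regular Cantor set. Fix an integer $m$ with $\log_2N\le m\lesssim(\log N)^3$, and put $L=20m$.

Given $z,s,j$, let $W$ be the dyadic interval of length $2^{-j-m}$ containing $\pi_sz$. Define a *tube* and its density by
$$T_j(z)=Q_j(z)\cap\pi_s^{-1}(W),\qquad d_j(z)=\mu(T_j(z))/|W|.$$
We ignore tubes of measure zero.

Divide $W$ into dyadic coarse cells of length $2^{-L/2}|W|$ and fine cells of length $2^{-L}|W|$. Let $\rho$ be the density obtained by spreading the projection of $\mu|_{T_j(z)}$ uniformly on each fine cell. Call a coarse cell *impure* if the part of $Q_j(z)$ over it meets two cubes of generation $j+L/2$. The *defect* of the tube is
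$$e_j(z,s)=\operatorname{avg}_W\Big[\big(\sqrt{\rho/d_j}-1\big)^2+(\rho/d_j+1)\mathbf 1_{\rm impure}\Big].$$
Define $e_j^\sharp$ in the same way, with the square replaced by $|\rho/d_j-1|$.

**Proposition 3.1.** *For $j\ge0$ and $\kappa\ge1/N$,*
$$\mathbb P(e_j\le\kappa)\lessapprox\kappa,\qquad\mathbb P(e_j^\sharp\le\kappa)\le(\log N)^C\kappa.$$

*Proof.* We treat $e_j$. The proof for $e_j^\sharp$ is identical, using strong tiling directions. We may assume that $\kappa$ is small. Put $\gamma_0=1/(8A)$, fix a power of two $\lambda\le\gamma_0/32$, and set $w_1=\lambda2^{-j-4m}$.

**Anchors.** Fix $s$ and a tube $T\subset Q=Q_j$ with defect at most $\kappa$. Let $\varepsilon$ be the integrand defining the defect, extended by zero outside $W$.

Consider the cubes $Q'\subset Q$ of generation $j+4m$ whose projections meet the middle half of $W$. They lie in $T$ and have total mass at least $\mu(T)/4$. In each, retain the points $z$ with
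$$\pi_sz\ge\max\pi_s(Q')-w_1/4.$$
By (R), the retained points have mass at least $c\mu(T)$.

Discard points over fine cells on which the Hardy–Littlewood maximal function of $\varepsilon$ everywhere exceeds $C_2\kappa$. These cells have total length $\lesssim|W|/C_2$. Since $\rho/d_j\le2+2\varepsilon$, they carry mass $\lesssim(1/C_2+\kappa)\mu(T)$. For large $C_2$ and small $\kappa$, mass $\gtrsim\mu(T)$ remains.

Call the remaining points *anchors*. Every anchor $z$ satisfies
$$\operatorname{avg}_{[\pi_sz-w,\ \pi_sz+w]}\varepsilon\lesssim\kappa\qquad(w\ge w_1). \tag{3.1}$$
It suffices to prove that each fixed $z$ is an anchor for a set of directions of measure $\lessapprox\kappa$.

**A gap near an anchor.** For an anchor $z$, put
$$U(w)=\{z'\in Q:|\pi_s(z'-z)|\le w\},\qquad Y(w)=\max_{z'\in U(w)}|z'-z|.$$
By (3.1), the interval $(\pi_sz+w_1/4,\ \pi_sz+w_1]$ meets $\pi_sQ$. It misses $\pi_sQ'$, so $Y(w_1)>2^{-j-4m}$.

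Let $w=8^kw_1$, with $k\ge0$ minimal such that $Y(8w)\le64Y(w)$. Write $Y=Y(w)$. Then $64^k2^{-j-4m}\le Y\le A2^{-j}$. Consequently
$$w\le\lambda Y,\qquad w_1\le w\le2^{-j-2m}.$$
In particular, $U(8w)\subset T$.

Choose $z'\in U(w)$ with $|z'-z|=Y$. The $y$-coordinates of $U(8w)$ omit an open interval of length $\gamma_0Y$ lying between those of $z$ and $z'$. Otherwise $z$ and $z'$ would be joined by a chain with steps at most $16w+2\gamma_0Y<Y/A$, contradicting (D).

The parts of $E$ in $B(z,w/2)$ and $B(z',w/2)$ lie in $U(2w)$, on opposite sides of this gap. Each has mass at least $w/(2A)$. A cube of generation $j+L/2$ has diameter less than $\gamma_0Y$. So a coarse cell with mass on both sides of the gap is impure.

**Rescaling.** Choose powers of two $H\in[64Y,128Y)$ and $D\in(d_j/2,d_j]$. We have $1\lesssim D\lesssim2^m$, where the lower bound follows from (R) and (3.1). Thus there are $O(m^3)$ possible triples $(w,H,D)$.

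Write $z=(x_0,y_0)$. Let $\nu$ be the image of $(Dw)^{-1}\mu|_{Q\cap B(z,H)}$ under
$$(x,y)\mapsto\big((x-x_0)/w,\ (y-y_0)/H\big).$$
Given $z$ and the triple, $\nu$ does not depend on $s$. Since $U(8w)\subset B(z,H)$, we have shown that $sH/w$ is a tiling direction for $\nu$, with error $C\kappa$ and parameters
$$\gamma=\gamma_0/128,\qquad q=1/(2AD),\qquad\omega_1=2^{-j-11m}/w,\qquad\omega=2^{-10m}\omega_1.$$

Partition $[-1,1]$ into intervals $I$ of length $w/H$. By Lemma 2.1, the directions under consideration have measure $\lessapprox\kappa D|I|$ in each $I$. If $I$ contains one of them, (T2) shows that every $\sigma\in I$ satisfies
$$\mu\{z''\in B(z,H):|\pi_\sigma(z''-z)|\le2w\}\ge Dw.$$
By (1.1), such intervals have total length $\lesssim m/D$. The factors $D$ cancel, and summing over the triples finishes the proof. ∎

Say that $z$ has a *collision at scale $j$* in direction $s$ if some $z'\in Q_j(z)\setminus Q_{j+1}(z)$ satisfies $|\pi_s(z'-z)|\le2^{-j-m}$. Let $\mathcal C(z,s)$ be the number of such $j$ with $0\le j<N$.

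**Proposition 3.2.** *For $V\ge1$, we have $\mathbb P(\mathcal C\le V)\lessapprox V/N$.*

*Proof.* Fix $s$, and let $j$ run over $0,L,\dots,(\lfloor N/L\rfloor-1)L$. The partitions into tubes $T_j$ are nested. With $\rho$ the step function of $T_j(z)$, put
$$X_j(z)=\Big(\frac{d_j(z)}{\rho(\pi_sz)}\Big)^{1/2}\times\begin{cases}1/2&\text{if }\pi_sz\text{ lies in an impure cell},\\1&\text{otherwise.}\end{cases}$$
This function is constant on each tube $T_{j+L}$. We use
$$\frac{t+1}2-\sqrt t=\frac{(\sqrt t-1)^2}2,\qquad\frac{t+1}2-\frac{\sqrt t}2\ge\frac{t+1}4,$$
with $t=\rho/d_j$, which has mean one on $W$. These give
$$\mathbb E_\mu[X_j\mid T_j]\le1-e_j/8.$$
So $\prod_jX_j\exp(e_j/8)$ has mean at most one. Outside a set of $\mu$-measure $1/N$,
$$\tfrac18\sum_je_j\le\log N+\sum_j\log(1/X_j). \tag{3.2}$$

There are $O(2^{j+m})$ tubes at level $j$. Outside a further set of measure $O(1/N)$, all the densities $d_j,d_{j+L}$ therefore lie in $[N^{-2},C2^m]$.

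If $z$ has no collision at the scales in $[j,j+L)$, then its coarse cell is not impure and $\rho(\pi_sz)=d_{j+L}(z)$. In every case $X_j\ge2^{-L/2-1}$. Hence
$$\log(1/X_j)\le\tfrac12\log(d_{j+L}/d_j)+CL\,\mathbf 1\{\text{a collision in }[j,j+L)\}.$$
The first terms telescope, so (3.2) gives $\sum_je_j\lesssim L(1+\mathcal C)$.

Apart from probability $O(1/N)$, the event $\mathcal C\le V$ thus forces $e_j\le CL^2V/N$ for at least half of the indices $j$. Markov's inequality and Proposition 3.1 complete the proof. ∎

## 4. A Fourier estimate

**Lemma 4.1.** *Fix a smooth compactly supported function $\psi$ on $\mathbb R$ with integral zero. There is $\eta=\eta(A)\in(0,1)$ such that every regular Cantor set with constant $A$ satisfies*
$$\int_{-1}^1\sup_{\xi\in\mathbb R}\big|\widehat\psi(\xi/\Lambda)\,\widehat\mu(\xi,s\xi)\big|\,ds\lesssim\Lambda^{-\eta}\qquad(\Lambda\ge2).$$

*Proof.* Let $n$ be a large constant. Let $z_1,\dots,z_n$ be independent with law $\mu$, and put $\Sigma=\sum z_i$. Fix $a\in\mathbb R^2$, and put $E'=a-E$.

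Condition on the cubes $Q_j(z_i)$, and write $r=2^{-j}$. In the $i$-th cube choose $u_i,v_i$ with $|u_i-v_i|\gtrsim r$. By the parallelogram law, they can be labelled so that $|\sum(u_i-v_i)|\gtrsim r\sqrt n$. The points
$$u_1+\dots+u_k+v_{k+1}+\dots+v_n\qquad(0\le k\le n)$$
form an $Ar$-chain. If all were within $r$ of $E'$, then $E'$ would contain an $(A+2)r$-chain of diameter $\gtrsim r\sqrt n$. For large $n$ this contradicts (D).

So one of these points is at distance more than $r$ from $E'$. With conditional probability at least $c>0$, every $z_i$ is within $r/(2n)$ of the corresponding summand. In that case the whole set $\sum_iQ_{j+j_0}(z_i)$ is at distance more than $r/4$ from $E'$, for a suitable constant $j_0$.

Iterating over $j=0,j_0,2j_0,\dots$ shows that $\operatorname{dist}(\Sigma,E')\le\delta$ has probability $\lesssim\delta^{\eta_0}$, for some $\eta_0\in(0,1)$. By (R),
$$\mu^{*(n+1)}(B(a,\delta))=\mathbb E\,\mu(B(a-\Sigma,\delta))\lesssim\delta^{1+\eta_0}.$$
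Smoothing at scale $1/R$ and using Plancherel's theorem, we get, with $p=2n+2$,
$$\int_{|\zeta|\le R}|\widehat\mu(\zeta)|^p\,d\zeta\lesssim R^{1-\eta_0}. \tag{4.1}$$

Put $\eta=\eta_0/(p+4)$. Outside the range $\Lambda^{1-\eta}\le|\xi|\le\Lambda^{1+\eta}$, we have $|\widehat\psi(\xi/\Lambda)|\lesssim\Lambda^{-\eta}$. Let $S$ be the set of $s\in[-1,1]$ for which $|\widehat\mu(\xi,s\xi)|>\Lambda^{-\eta}$ for some $\xi$ in this range.

Since $|\widehat\mu|$ is Lipschitz, half of this lower bound persists on a $\xi$-interval of length $\gtrsim\Lambda^{-\eta}$. The map $(\xi,s)\mapsto(\xi,s\xi)$ has Jacobian $|\xi|$, so (4.1) gives
$$|S|\,\Lambda^{1-(p+2)\eta}\lesssim\Lambda^{1+\eta-\eta_0}.$$
Hence $|S|\lesssim\Lambda^{-\eta}$, which proves the lemma. ∎

## 5. From collisions to high density

Define the maximal density
$$M(z,s)=\sup_{w\ge2^{-2N}}\frac{\mu\{z':|\pi_s(z'-z)|\le w\}}w.$$

**Proposition 5.1.** *For $1\le K\le N$,*
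$$\big|\big\{s\in[-1,1]:\mu\{z:M(z,s)\le K\}\ge\tfrac12\big\}\big|\lessapprox K/N.$$

Apart from its use of Proposition 3.2, the proof loses only powers of $\log N$.

Fix a smooth $\phi\ge0$ supported in $[-1,1]$, positive on $[-\frac12,\frac12]$, with integral one. Write $\phi_\delta(t)=\delta^{-1}\phi(t/\delta)$ and $\psi=\phi-\phi_{1/2}$. Take $\eta$ from Lemma 4.1 for the constant $A^3$. Let $\Lambda$ be the least power of two with $\Lambda^\eta\ge N^{10}$. Set
$$\Gamma=\Lambda^3=2^b,\qquad\ell=2\log_2N,\qquad m=(\ell^2+1)b.$$
We use collisions with this value of $m$.

### 5.1. Lists of colliding cubes

For $1\le i\le\ell^2+1$, let $I_i(s)$ be the dyadic interval of length $\Gamma^{-i}$ containing $s$. For $0\le j<N$, let $\mathcal B_{j,i}(z,s)$ consist of the cubes $B\subset Q_j(z)\setminus Q_{j+1}(z)$ of generation $j+ib$ such that
$$|\pi_\sigma(z'-z'')|\le2^{-j-ib}$$
for some $\sigma\in I_i(s)$, $z'\in Q_{j+ib}(z)$ and $z''\in B$. This list depends only on $I_i(s)$ and $Q_{j+ib}(z)$. For a cube in the list, every such choice of $\sigma,z',z''$ satisfies
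$$|\pi_\sigma(z'-z'')|\le C_02^{-j-ib},\qquad|y(z')-y(z'')|\asymp2^{-j}. \tag{5.1}$$

Put $n_{j,i}=\#\mathcal B_{j,i}$ and $\mathcal C_i=\#\{j:n_{j,i}>0\}$. Every member of $\mathcal B_{j,i+1}$ lies in a member of $\mathcal B_{j,i}$. Thus
$$N\ge\mathcal C_1\ge\dots\ge\mathcal C_{\ell^2+1}\ge\mathcal C.$$

If $M(z,s)\le K$ and $\mathcal C(z,s)\ge1$, then for some $i\le\ell^2$,
$$\sum_{j:\,n_{j,i}>0}\frac{n_{j,i+1}}{n_{j,i}}\ge\frac{\mathcal C_i}{4\ell}. \tag{5.2}$$
Indeed, some $i_0$ satisfies $\mathcal C_{i_0+\ell}\ge\mathcal C_{i_0}/2$. By (5.1), $n_{j,i}\lesssim K$, so $n_{j,i}<2^\ell$. For each $j$ counted by $\mathcal C_{i_0+\ell}$, one of the ratios with $i_0\le i<i_0+\ell$ is therefore at least $1/2$. Averaging over these $i$ proves (5.2).

### 5.2. Truncated projections

We truncate densities by F. Riesz's rising sun construction. For each cube $B$ fix $c_B\in B$, and put
$$F_B(t,s)=\mu\{z'\in B:\pi_s(z'-c_B)\le t\},\qquad G_B(t,s)=\inf_{v\ge0}\big(F_B(t-v,s)+2Kv\big).$$
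Then $0\le G_B\le F_B$, and $G_B$ is nondecreasing and $2K$-Lipschitz in $t$. So $g_B=\partial_tG_B$ takes values in $[0,2K]$. With $D_B=\operatorname{diam}B$, the function $G_B$ inherits from $F_B$ the inequalities
$$G_B(t-D_B|h|,s)\le G_B(t,s+h)\le G_B(t+D_B|h|,s). \tag{5.3}$$
Consequently $g_B*\phi_\delta$, with convolution in $t$, has Lipschitz constants $O(K/\delta)$ in $t$ and $O(KD_B/\delta)$ in $s$.

Define
$$a_B^\delta(z,s)=(g_B*\phi_\delta)(\pi_s(z-c_B),s),\qquad H_B^\delta(z,s)=(G_B*\phi_\delta)(\pi_s(z-c_B),s).$$
If $M(z,s)\le K$ and $\delta\ge\delta_*:=2^{2-2N}$, then
$$\frac{\mu\{z'\in B:|\pi_s(z'-z)|\le\delta/4\}}\delta\lesssim a_B^\delta(z,s)\lesssim\frac{\mu\{z'\in B:|\pi_s(z'-z)|\le2\delta\}}\delta. \tag{5.4}$$

To check this, put $t=\pi_s(z-c_B)$ and suppress $B$ and $s$.

* For $v>\delta/4$, we have $F(t+\delta/4)-F(t+\delta/2-v)\le Kv$. Hence $G(t+\delta/2)\ge F(t+\delta/4)$.
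* For $v>\delta$, we have $F(t-2\delta)-F(t-\delta-v)\le2Kv$. Hence $G(t-\delta)\ge F(t-2\delta)$.

Together with $G\le F$, these give (5.4).

By (5.3), $H_B^\delta$ is Lipschitz in $s$, and almost everywhere
$$\partial_sH_B^\delta=\big(y(z)-y(c_B)+O(D_B)\big)\,a_B^\delta. \tag{5.5}$$
Suppose $B\in\mathcal B_{j,i}(z,s)$ and $I=I_i(s)$. By (5.1), the factor in parentheses has constant sign and size comparable to $2^{-j}$. Also $0\le H_B^\delta\le\mu(B)\lesssim2^{-j}|I|$. Therefore, for every $\delta>0$,
$$\int_Ia_B^\delta(z,\sigma)\,d\sigma\lesssim|I|. \tag{5.6}$$

### 5.3. The second moment

Fix $i\le\ell^2$ and $V\ge1$. Let $\chi_j=1$ if $n_{j,i}>0$ and at most $V$ indices $j'\le j$ have $n_{j',i}>0$. Otherwise let $\chi_j=0$. Then $\sum_j\chi_j\le V$, and $\chi_j$ depends only on $I_i(s)$ and $Q_{j+ib}(z)$.

Fix a power of two $C_1\ge4C_0$, and put $\Delta_j=C_12^{-j}\Gamma^{-i-1}$. Define
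$$Z_j=\frac{\chi_j}{n_{j,i}}\sum_{B\in\mathcal B_{j,i}}\big(a_B^{\Delta_j}-a_B^{\delta_*}\big),$$
with $Z_j=0$ when the list is empty.

**Lemma 5.2.** *If $\mathcal U\subset[-1,1]$ is a union of dyadic intervals of length $\Gamma^{-i}$, then*
$$\int_{\mathcal U}\int\Big(\sum_jZ_j\Big)^2d\mu\,ds\lesssim bKV|\mathcal U|+N^{-2}.$$

*Proof.* We have $|Z_j|\le2K$. By (5.6), $\int_I|Z_j|\,ds\lesssim\chi_j|I|$ on each dyadic interval $I$ of length $\Gamma^{-i}$. Hence the pairs with $|j_1-j_2|<b$ contribute $O(bKV|\mathcal U|)$.

Now suppose $j_2\ge j_1+b$. Fix $I$ and a cube $P$ of generation $j_2+ib$. Both lists and both factors $\chi$ are constant on $P\times I$. Choose cubes $B_1,B_2$ from the respective lists. The differences defining $Z_{j_1}$ and $Z_{j_2}$ telescope into $O(N)$ terms of the form
$$f_k=a_{B_k}^{\delta_k}-a_{B_k}^{\delta_k/2}\qquad(k=1,2),$$
where $\delta_k\le\Delta_{j_k}$ is a power of two. Put $\alpha_k=2^{j_k}\delta_k$. Then
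$$\alpha_k\lesssim|I|/\Gamma,\qquad|f_k|\lesssim K,\qquad|\nabla_zf_k|\lesssim K/\delta_k,\qquad|\partial_sf_k|\lesssim K/\alpha_k.$$

**Case 1: $\alpha_1\le\alpha_2/\Lambda$.** Put
$$\Theta=\frac{H_{B_1}^{\delta_1}-H_{B_1}^{\delta_1/2}}{y(z)-y(c_{B_1})}.$$
Then $|\Theta|\lesssim K\alpha_1$, and (5.5) gives $f_1=\partial_s\Theta+O(K/\Gamma)$. Integration by parts yields, for every $z\in P$,
$$\Big|\int_If_1f_2\,ds\Big|\lesssim K^2\Big(\alpha_1+|I|\frac{\alpha_1}{\alpha_2}+\frac{|I|}\Gamma\Big)\lesssim\frac{K^2|I|}\Lambda.$$

**Case 2: $\alpha_1>\alpha_2/\Lambda$.** Here $\delta_1\ge\Gamma\delta_2/\Lambda=\Lambda^2\delta_2$. Partition $P$ into the cubes $R$ of generation $\log_2(1/(\Lambda\delta_2))$. This is possible because $\Lambda\delta_2\le2^{-j_2-ib}$. For fixed $s$, the function $f_1$ varies by $O(K/\Lambda)$ on each $R$.

Let $\mu_R=\mu|_R/\mu(R)$ and
$$\beta_R(s)=\sup_\xi|\widehat\psi(\delta_2\xi)\,\widehat{\mu_R}(\xi,s\xi)|.$$
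Lemma 4.1 for the rescaled cube gives $\int_{-1}^1\beta_R\lesssim\Lambda^{-\eta}$.

The mean of $f_2(\cdot,s)$ over $R$ equals $\Psi(\pi_s(c_R-c_{B_2}),s)$, where
$$\Psi(t,s)=\int(g_{B_2}*\psi_{\delta_2})\big(t+\pi_s(z-c_R),s\big)\,d\mu_R(z).$$
For fixed $s$, this is the convolution of $g_{B_2}$ with a kernel supported in an interval of length $O(\Lambda\delta_2)$. The Fourier transform of that kernel is bounded by $\beta_R(s)$. By Plancherel's theorem and $|g_{B_2}|\le2K$, the mean of $|\Psi(\cdot,s)|$ over any interval of length comparable to $\Lambda\delta_2$ is $O(K\beta_R(s))$.

Divide $I$ into intervals $J$ of length $\Lambda\alpha_2$. In each, choose $s_J$ with $\beta_R(s_J)\le\operatorname{avg}_J\beta_R$. Both $B_2$ and $R$ have diameter $\lesssim2^{-j_2}/\Gamma$. Hence, for $s\in J$,
$$|\Psi(t,s)-\Psi(t,s_J)|\lesssim\frac{K2^{-j_2}}{\Gamma\delta_2}\,\Lambda\alpha_2\le\frac K\Lambda.$$
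As $s$ runs over $J$, the point $\pi_s(c_R-c_{B_2})$ runs linearly over an interval of length comparable to $\Lambda\delta_2$. It follows that
$$\int_I\Big|\int f_2\,d\mu_R\Big|\,ds\lesssim K\int_I(\beta_R+1/\Lambda)\,ds.$$
Since $f_1$ is nearly constant on each $R$,
$$\Big|\int_I\int_Pf_1f_2\,d\mu\,ds\Big|\lesssim K^2\sum_{R\subset P}\mu(R)\int_I(\beta_R+1/\Lambda)\,ds.$$

The bounds in both cases are independent of $B_1,B_2$. Average over these cubes and sum over $P$ and $I$. The result is $O(K^2\Lambda^{-\eta})$ for each of the $O(N^4)$ choices of $j_1,j_2,\delta_1,\delta_2$. Since $K\le N$ and $\Lambda^\eta\ge N^{10}$, the lemma follows. ∎

### 5.4. Proof of Proposition 5.1

Let $C_3$ be large. For $i\le\ell^2$ and a power of two $V\in[C_3K\ell,2N]$, let $\mathcal E(i,V)$ be the event that $M\le K$, that $V/2<\mathcal C_i\le V$, and that (5.2) holds.

On this event, $\chi_j=1$ whenever $n_{j,i}>0$. By (5.1) and (5.4),
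$$\sum_{B\in\mathcal B_{j,i}}a_B^{\Delta_j}\gtrsim n_{j,i+1}.$$
The cubes in the lists $\mathcal B_{j,i}$, $0\le j<N$, are all disjoint. So (5.4) also gives $\sum_j\sum_Ba_B^{\delta_*}\lesssim K$. Therefore
$$\sum_jZ_j\ge cV/\ell-CK\gtrsim V/\ell\qquad\text{on }\mathcal E(i,V). \tag{5.7}$$

Suppose that $\mu\{M(\cdot,s)\le K\}\ge1/2$. The directions with $\mu\{\mathcal C(\cdot,s)\le C_3K\ell\}\ge1/4$ have measure $\lessapprox K/N$ by Proposition 3.2. For any other $s$, one of the $O(\ell^3)$ events $\mathcal E(i,V)$ has an $s$-section of $\mu$-measure at least $c\ell^{-3}$.

Fix $(i,V)$. All the corresponding directions lie in
$$\mathcal U=\big\{s:\mu\{\mathcal C_i(\cdot,s)\le V\}\ge c\ell^{-3}\big\}.$$
This is a union of dyadic intervals of length $\Gamma^{-i}$. Since $\mathcal C\le\mathcal C_i$, Proposition 3.2 gives $|\mathcal U|\lessapprox V/N$. By (5.7), Lemma 5.2 and Chebyshev's inequality, these directions have measure
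$$\lesssim\ell^3\Big(\frac\ell V\Big)^2\big(bKV|\mathcal U|+N^{-2}\big)\lessapprox\frac KN.$$
Summing over $(i,V)$ completes the proof. ∎

## 6. Proof of Theorem 1

For a cube $Q$ of generation $j$, let $M_Q$ be the maximal density of its rescaled copy. Let $K_Q(s)$ be the least $K\in\{1,2,4,\dots,N\}$ such that $M_Q(\cdot,s)\le K$ on at least half of the mass of $Q$. If there is no such $K$, put $K_Q(s)=N$. Summing Proposition 5.1 over these $K$ gives
$$\int_{-1}^1\frac{ds}{K_Q(s)}\lessapprox\frac1N. \tag{6.1}$$

Put $Q^*=\{z\in Q:M_Q(z,s)>K_Q(s)/2\}$ if $K_Q(s)\ge2$, and $Q^*=Q$ otherwise. Then $\mu(Q^*)\ge\mu(Q)/2$.

If $K_Q(s)\ge2$, each point of $\pi_sQ^*$ is the centre of an interval of radius $w\ge2^{-j-2N}$ over which $Q$ has mass $\gtrsim K_Q(s)w$. By Vitali's lemma, the $C2^{-j-2N}$-neighbourhood of $\pi_sQ^*$ has length $\lesssim\mu(Q)/K_Q(s)$. For $K_Q(s)=1$ this bound is trivial.

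Fix $s$ and start with the cubes of generation zero. From each current cube $Q$, remove the subcubes $2N$ generations below it that meet $Q^*$. Repeat with the remaining subcubes. Each round removes at least half of the remaining mass, so after $k=\log_2N$ rounds the remaining mass is at most $1/N$. For $\delta=2^{-2Nk}$, we obtain
$$|\pi_sE(\delta)|\lesssim\frac1N+\sum_{t=0}^{k-1}\ \sum_{Q\text{ of generation }2Nt}\frac{\mu(Q)}{K_Q(s)}.$$
Integrating and using (6.1) gives $\operatorname{Fav}(E(\delta))\lessapprox1/N$.

Given a large $n$, take the largest power of two $N$ with $2N\log_2N\le n$. Then $N\gtrsim n/\log n$, and the upper bound follows. Bounded $n$ are covered by increasing $C$. ∎

## 7. Proof of Theorem 2

Normalize so that $\operatorname{diam}E\le1$, and let $\mu$ be the natural measure. Strong separation gives (R) and (D). It suffices to improve Proposition 3.2 to
$$\mathbb P(\mathcal C\le V)\le(\log N)^CV/N. \tag{7.1}$$
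Section 5 then loses only powers of $\log N$. So does Section 6, when we run it with cylinders of levels $2Nt$ in place of cubes, since every cylinder is a homothetic copy of $E$.

**Colliding words.** Fix $s$. Call a word of length $2m$ *colliding* if the projection of its cylinder is within $2k^{-2m}$ of the projection of a level-$2m$ cylinder with a different first letter. Let $p=p(s)$ be the proportion of colliding words.

If the letters $i+1,\dots,i+2m$ of $z$ form a colliding word, then $z$ has a collision at a scale $j$ with $2^{-j}\asymp k^{-i}$. Disjoint blocks of letters are independent. Thus $\mathcal C(\cdot,s)$ dominates a binomial variable with mean $\gtrsim Np/m$. By Chernoff's bound, $\mu\{\mathcal C\le V\}\le1/N$ unless
$$p<p_0:=Cm(V+\log N)/N.$$
It remains to show that the directions with $p<p_0$ have measure at most $(\log N)^Cp_0$.

**An approximate tile.** Let $\Omega_i$ be the $k^{-i}$-neighbourhood of $\pi_sE$. For a word $v$, let $\bar S_v$ be the map of the line with $\bar S_v\circ\pi_s=\pi_s\circ S_v$. Then
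$$\Omega_{i+l}=\bigcup_{|v|=l}\bar S_v\Omega_i\subset\Omega_i,\qquad\sum_{|v|=l}|\bar S_v\Omega_i|=|\Omega_i|.$$

Cauchy–Schwarz and (1.1) give $\int_{-1}^1|\Omega_i|^{-1}ds\lesssim i$ for $i\ge1$. Put $i_*=2m\log_2(4N)$. After discarding directions of measure $O(i_*/N)$, we have $|\Omega_{i_*}|\ge1/N$. Since $|\Omega_0|<4$, some $i\le i_*$ satisfies $|\Omega_{i+2m}|\ge|\Omega_i|/2$. Put $i_1=i+2m$ and $\Omega=\Omega_{i_1}$.

For $l\ge i_1$, a point lying in two of the sets $\bar S_1\Omega_l,\dots,\bar S_k\Omega_l$ lies in $\bar S_v\Omega_{l+1-2m}$ for some colliding word $v$. Therefore
$$|\Omega_l|-|\Omega_{l+1}|\le kp\,|\Omega_{l+1-2m}|\le2kp\,|\Omega|.$$

For $l\ge1$, the probability density $g_l=|\Omega|^{-1}\sum_{|v|=l}\mathbf 1_{\bar S_v\Omega}$ dominates $|\Omega|^{-1}\mathbf 1_{\Omega_{i_1+l}}$. Hence
$$\big\|g_l-\mathbf 1_\Omega/|\Omega|\big\|_1\lesssim lp. \tag{7.2}$$
Moreover, $g_l\,dt$ can be transported to $\pi_s\mu$ by moving each point a distance $O(k^{-l})$.

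**Small defect in $L^1$.** Use the tubes of Section 3 with parameter $m'=\lceil2m\log_2k\rceil$ and $L'=20m'$. Choose $j,l\le(\log N)^C$, independently of $s$, such that
$$2^{-j}\le k^{-i_*-2m}/N,\qquad k^{-l}\le2^{-j-m'-L'}/N.$$

The components of $\Omega$ have length at least $2k^{-i_1}$. So the density $\mathbf 1_\Omega/|\Omega|$ gives mass $O(1/N)$ to the intervals $W$ containing an endpoint of a component. It also gives mass $O(1/N)$ to the $O(k^{-l})$-neighbourhood of the endpoints of the fine cells. By (7.2), the fine-cell density $\bar\rho$ of $\pi_s\mu$ satisfies
$$\big\|\bar\rho-\mathbf 1_\Omega/|\Omega|\big\|_1\lesssim lp+1/N. \tag{7.3}$$

Suppose that $z$ lies over an impure cell of its tube, or over an interval $W$ shared by two cubes of generation $j$. Then some $z'\in E$ satisfies
$$|z-z'|>2^{-j-L'},\qquad|\pi_s(z-z')|\le2^{-m'}|z-z'|.$$
The $2m$ letters of $z$ starting at its first difference from $z'$ form a colliding word. There are $O(j+L')$ possible starting positions, so these points $z$ have mass $O((j+L')p)$.

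On an interval $W$ which is not shared, the tube density $\rho$ equals $\bar\rho$. Also $\int_W|\rho-d_j|\le2\int_W|\rho-c|$ for every constant $c$. Together with (7.3), this gives
$$\int e_j^\sharp\,d\mu\lesssim\sum_{\text{tubes}}\int_W\big(|\rho-d_j|+\rho\mathbf 1_{\rm impure}\big)\lesssim(j+L'+l)p+1/N.$$

If $p<p_0$, then $e_j^\sharp\le(\log N)^Cp_0$ on at least half of the mass. By the second estimate of Proposition 3.1, such directions have measure at most $(\log N)^{C'}p_0$. This proves (7.1) and Theorem 2. ∎
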